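# Averaging over the frequency: Cantor spectrum for all analytic potentials, and skew-shifts at weak coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be any non-constant real-analytic function on the circle. We show that the Lyapunov exponent of the potential $f(x+ny)$, averaged over any set of frequencies $y$ of positive measure, is positive at almost every energy. It follows that the spectrum is a Cantor set for almost every frequency. We also deduce that skew-shift operators with generic frequency have no absolutely continuous spectrum at any coupling, and that the potentials $f(n^\rho)$ are localized for all non-integer $\rho>1$.

## 1. Introduction

Let $(H_Vu)_n=u_{n+1}+u_{n-1}+V(n)u_n$, with transfer matrices $A_n(E)$. Throughout, $f:\mathbb T=\mathbb R/\mathbb Z\to\mathbb R$ is **real-analytic and non-constant**. The coupling constant is absorbed into $f$.

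### Cantor spectrum

For irrational $y$, let $\Sigma_y$ be the spectrum for $V(n)=f(x+ny)$. The best known results on when $\Sigma_y$ is a Cantor set are the following.

- For the cosine this is the Ten Martini Problem, completed by Avila–Jitomirskaya [AJ]. Ge–Jitomirskaya–You [GJY1] extended the result to their Type I operators.
- Where the Lyapunov exponent is positive, Goldstein–Schlag [GS] proved it for every $f$ and almost every $y$. Ge–Jitomirskaya–You [GJY2] recently reached every irrational $y$; see also [HSY].
- Where the exponent vanishes, Eliasson [E] and Puig [P] proved it for *generic* small $f$ at a fixed Diophantine frequency.
- It can fail. Argentieri and Avila found analytic counterexamples, as reported in [GJY1].

To my knowledge, the zero-exponent regime remained open for an arbitrary given $f$.

**Theorem A.** *For every $f$, the spectrum $\Sigma_y$ is a Cantor set for Lebesgue almost every $y$.*

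By the counterexamples, "almost every" cannot be replaced by "every irrational".

### Skew-shifts

For $d\ge2$ and $x\in\mathbb T^d$, consider
$$V(n)=f\Big(\alpha\binom nd+\sum_{j<d}x_j\binom nj\Big).\tag{1}$$
For $d=2$, $f=2\lambda\cos2\pi(\cdot)$ and irrational $\alpha$, a well-known conjecture says that the Lyapunov exponent is positive for all $\lambda>0$; see [HLS, DSt]. Herman's bound gives this for $\lambda>1$. For small $\lambda$ and suitable small $\alpha$, Bourgain [B2] showed that the exponent vanishes only on a set of energies of small measure. Krüger [K3] obtained a similar conclusion for large $d$. These results do not exclude absolutely continuous spectrum at weak coupling for any $\alpha$.

**Theorem B.** *There is a dense $G_\delta$ set of irrational $\alpha$ such that, for every $d\ge2$ and every $f$, the Lyapunov exponent of (1) is positive at almost every energy. For every $x$ there is no absolutely continuous spectrum. For almost every $x$ and almost every boundary condition, the half-line operator has pure point spectrum with exponentially decaying eigenfunctions.*

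The full conjecture concerns every irrational $\alpha$ and every energy. I do not prove that statement.

### The potentials $f(n^\rho)$

These pseudorandom potentials were studied by Griniasty–Fishman [GF]. To exclude absolutely continuous spectrum for $\rho>1$, Last and Simon [LS] conjectured that the almost Mathieu spectra, over all frequencies and phases, have no common point; see also [K2]. Bourgain [B1] treated most energies at small coupling.

**Theorem C.** *Let $V(n)=f(cn^\rho)$ for $n\ge1$, where $c\ne0$ and $\rho>1$ is not an integer. Then $\lim\frac1n\log\|A_n(E)\|$ exists and is positive for almost every $E$. There is no absolutely continuous spectrum. For almost every boundary condition the spectrum is pure point, with exponentially decaying eigenfunctions.*

*Moreover, $\bigcap_{x,y\in\mathbb T}\sigma(H_{f(x+\cdot\,y)})$ has measure zero.*

The last assertion is the Last–Simon conjecture up to a null set, for every $f$. For $0<\rho<1$, absolutely continuous spectrum does occur at small coupling [St].

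### The method

Krüger [K1] showed that the Lyapunov exponent of a non-ergodic potential is the average of the exponents of the ergodic components of its empirical measure. For $f(n^\rho)$ this is an integral over a frequency. We take such frequency averages as the basic object.

Let $P:\mathbb Z\to\mathbb T$ have period $q$. For $V(n)=f(x+ny+P(n))$, put
$$\gamma(y,E)=\lim_{n\to\infty}\frac1n\int_{\mathbb T}\log\|A_n(E)\|\,dx .$$

**Theorem D.** *For every $f$, every periodic $P$ and every $Y\subset\mathbb T$ of positive measure,*
$$\int_Y\gamma(y,E)\,dy>0\quad\text{for almost every }E.$$

Sections 2 and 3 deduce Theorems A–C from this. To prove Theorem D, we follow one spectral gap as the frequency varies. The coefficient that opens the gap extends holomorphically to complex frequencies. If it vanishes on a real set of positive measure, it vanishes identically. We rule this out by a computation at $\operatorname{Im}y=+\infty$.

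The use of complex frequencies in KAM theory goes back to Kolmogorov, Arnold and Herman; see [CMS] for the resulting uniqueness phenomenon. The counterterm method is due to Arnold and Moser. Opening a gap by a resonant coefficient follows Moser–Pöschel [MP].

## 2. Non-ergodic mixtures

Let $\mu$ be a shift-invariant probability measure on $[-R,R]^{\mathbb Z}$. Define
$$L_\mu(E)=\lim_n\frac1n\int\log\|A_n(E)\|\,d\mu,\qquad N_\mu(E)=\int\langle\delta_0,1_{(-\infty,E]}(H_V)\delta_0\rangle\,d\mu,$$
and $Z_\mu=\{E\in\mathbb R:L_\mu(E)=0\}$.

As in [K1], both functions are averages over the ergodic components of $\mu$. Hence the Thouless formula $L_\mu(E)=\int\log|E-t|\,dN_\mu(t)$ holds.

For compactly supported probability distributions $N_1,N_2$, integration by parts and the $L^2$ isometry of the Hilbert transform give
$$\Big\|\int\log|\cdot-t|\,d(N_1-N_2)(t)\Big\|_{L^2(\mathbb R)}=\pi\|N_1-N_2\|_{L^2(\mathbb R)}.\tag{2}$$

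**Lemma 1** (compare [AD]). *The map $\mu\mapsto L_\mu\in L^2_{\rm loc}$ is weak-$*$ continuous, and $\mu\mapsto|Z_\mu|$ is upper semicontinuous.*

*Proof.* The moments of $dN_\mu$ are continuous in $\mu$. Thus $\mu_j\to\mu$ implies $\|N_{\mu_j}-N_\mu\|_2\to0$, and (2) applies. Also,
$$|Z_\mu|=\inf_{M>0}\int_{-R-2}^{R+2}(1-ML_\mu)_+\,dE$$
is an infimum of continuous functions of $\mu$. ∎

**Lemma 2** (assuming Theorem D). *Suppose that, for some periodic $P$, the support of $\mu$ contains $f(x+ny+P(n))$ for all $x,y$. Then $|Z_\mu|=0$.*

*Proof.* By Fubini, the exponent of almost every ergodic component vanishes almost everywhere on $Z_\mu$. By Kotani theory [Si], $\mu$-almost every potential is therefore reflectionless on $Z_\mu$. This is the argument of [K1, Theorem 1.1].

The potentials in $[-R,R]^{\mathbb Z}$ that are reflectionless on a given set form a closed set. Each has that set in the essential support of its absolutely continuous spectrum [R]. So this holds throughout $\operatorname{supp}\mu$.

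By the Ishii–Pastur theorem, $\gamma(y,\cdot)=0$ almost everywhere on $Z_\mu$ for every irrational $y$. Apply Theorem D with $Y=\mathbb T$. ∎

## 3. Theorem D implies Theorems A–C

We use the following standard consequence of Ruelle's deterministic Oseledets theorem and spectral averaging [CL].

**(L)** If $\lim\frac1n\log\|A_n(E)\|$ exists and is positive for almost every $E$, then the half-line operator has no absolutely continuous spectrum. For almost every boundary condition it has pure point spectrum with exponentially decaying eigenfunctions.

### Proof of Theorem A

Take $P=0$. For an interval $J$, let $Y_J=\{y:\int_J\gamma(y,E)\,dE=0\}$. Theorem D gives $|Y_J|=0$. Using intervals with rational endpoints, we see that $\{E:\gamma(y,E)>0\}$ is dense for almost every $y$.

The function $\gamma$ is jointly continuous at every point with irrational $y$ [BJ]. By [GS, Theorem 1.1], if $\gamma>0$ on an open rectangle $I\times J$, then $\Sigma_y\cap J$ is nowhere dense for almost every $y\in I$.

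Apply this to all such rectangles with rational corners. It follows that, for almost every $y$, the set $\Sigma_y$ contains no interval. The spectrum of an ergodic Schrödinger operator has no isolated points [CL]. ∎

### Proof of Theorem B

Let $\mu(\alpha,f,d)$ be the law of (1) for uniformly distributed $x$. It is shift-invariant and depends continuously on $(\alpha,f)\in\mathbb T\times C(\mathbb T)$. If $\alpha$ is rational, then $P(n)=\alpha\binom nd$ is periodic mod 1. Lemma 2 then gives $|Z_{\mu(\alpha,f,d)}|=0$.

Let $\mathcal F_j$ be the set of $f$ that are holomorphic and bounded by $j$ on $|\operatorname{Im}x|<1/j$ and satisfy $\max_{\mathbb T}f-\min_{\mathbb T}f\ge1/j$. These sets are compact in $C(\mathbb T)$, increase with $j$, and exhaust all $f$. By Lemma 1,
$$\mathcal U_{j,d}=\{\alpha:|Z_{\mu(\alpha,f,d)}|<1/j\text{ for all }f\in\mathcal F_j\}$$
is open. It contains the rationals. The required $G_\delta$ set is $\bigcap_{j,d}\mathcal U_{j,d}\setminus\mathbb Q$.

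For such $\alpha$, the Ishii–Pastur theorem excludes absolutely continuous spectrum for almost every $x$. The skew-shift is minimal, so this extends to every $x$ [LS, Theorem 1.5]. The last assertion follows from the subadditive ergodic theorem, Fubini and (L). ∎

### Proof of Theorem C

Put $d=\lfloor\rho\rfloor\ge1$. Let $\mu$ be the law of $n\mapsto f(\sum_{j\le d}x_jn^j)$ for uniform $x\in\mathbb T^{d+1}$. By Lemma 2, $L_\mu>0$ almost everywhere. We show that $\frac1n\log\|A_n\|\to L_\mu$ almost everywhere. This sharpens the $\limsup$ formula of [K1], and (L) then applies.

Let $\xi_j(t)=c\binom\rho jt^{\rho-j}$ for $0\le j\le d$. Take $m\in\mathbb Z^{d+1}$ with $0<|m|\le M^{1/4}$, and let $j$ be the first index with $m_j\ne0$. For large $M$, the derivative of $m\cdot\xi$ of order $d-j+2$ has size comparable to $|m_j|M^{\rho-d-2}$ on $[M,2M]$.

Van der Corput's derivative test therefore gives a uniform power saving for the exponential sums with phase $m\cdot\xi$. By the Erdős–Turán–Koksma inequality, there is $\beta>0$ such that, for Lipschitz $\Psi$ on $\mathbb T^{d+1}$,
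$$\Big|\frac1n\sum_{t=1}^n\Psi(\xi(t))-\int\Psi\Big|\le Cn^{-\beta}\|\Psi\|_{\rm Lip}.$$

Let $N_I$ be the normalized eigenvalue counting function on an interval $I\subset\mathbb Z$. Cutting into blocks of length $\ell$ gives, uniformly in $E$,
$$N_{[1,n]}=\frac1n\sum_{t=1}^nN_{[t,t+\ell)}+O\Big(\frac1\ell+\frac\ell n\Big),\qquad N_\mu=\int N_{[0,\ell)}\,d\mu+O\Big(\frac1\ell\Big).$$
Changing a potential by at most $\varepsilon$ changes $N_I$ by at most $\varepsilon$ in $L^1(dE)$. Taylor's formula and the equidistribution estimate now yield
$$\|N_{[1,n]}-N_\mu\|_1\le C\big(\ell^{-1}+\ell/n+\ell^{d+1}n^{\rho-d-1}+\ell^dn^{-\beta}\big).$$
Taking $\ell$ to be a small power of $n$ gives polynomial decay in $L^1$, and hence in $L^2$.

Up to sign, the entries of $A_n$ are the characteristic polynomials of intervals differing from $[1,n]$ by at most two sites. By (2), their normalized logarithms converge to $L_\mu$ in $L^2$ at a polynomial rate. They therefore converge almost everywhere along $n=j^p$, for a large fixed integer $p$. Since $\log\|A_n\|$ has bounded increments, the full sequence $\frac1n\log\|A_n\|$ converges.

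Finally, let $Z$ be the intersection of spectra in the statement. For rational $y$ the operators are periodic, so $\gamma(y,\cdot)=0$ on $Z$. By Lemma 1, this holds almost everywhere on $Z$ for every $y$. Theorem D gives $|Z|=0$. ∎

## 4. Reduction of Theorem D to two propositions

### Notation

Write $e(t)=e^{2\pi it}$, and $\|t\|_q=\operatorname{dist}(t,q^{-1}\mathbb Z)$ for $t\in\mathbb C$. On $\Omega=(\mathbb Z/q\mathbb Z)\times\mathbb T$, let $\langle\cdot\rangle$ denote the mean, and set
$$F(n,x)=f(x+P(n)),\qquad T_y\varphi(n,x)=\varphi(n+1,x+y),$$
$$S_E=\begin{pmatrix}E-F&-1\\1&0\end{pmatrix},\qquad\Lambda(\theta)=\begin{pmatrix}e(\theta)&0\\0&e(-\theta)\end{pmatrix}.$$
The characters $\chi_{j,r}=e(jx+rn/q)$ satisfy $T_y\chi_{j,r}=e(jy+r/q)\chi_{j,r}$, also for complex $y$.

### Regular points

Call a real pair $(y_*,E_*)$ *regular* if the following two conditions hold.

1. The equation $g+1/T_{y_*}g=E_*-F$ has a real-analytic solution $g:\Omega\to\mathbb C_+$.
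2. With $\theta_*=\frac i{2\pi}\langle\log g\rangle$, there is $\kappa>0$ such that
$$\|jy_*\|_q\ge\kappa|j|^{-2}\quad(j\ne0),\qquad\|2\theta_*-jy_*\|_q\ge\kappa(1+|j|)^{-2}\quad(j\in\mathbb Z).\tag{3}$$

The number $\theta_*$ is real, because $\operatorname{Im}g=T_{y_*}(\operatorname{Im}g/|g|^2)$.

**Lemma 3.** *For almost every $y_*$, the pair $(y_*,E_*)$ is regular for almost every $E_*$ with $\gamma(y_*,E_*)=0$.*

*Proof.* We use the theorem of Avila–Krikorian [AK, §1.2, steps (2)–(6), and Remark 1.5]. It states that the following holds for almost every frequency $\omega$. Consider an analytic $SL(2,\mathbb R)$ cocycle that is homotopic to the identity and $L^2$-conjugate to rotations. If its rotation number lies outside a null set depending only on $\omega$, then it is analytically conjugate to a constant rotation.

Apply this to the $q$-step cocycle, with $\omega=qy_*$. Twice its rotation number equals $-qN(E)$ mod 1, where $N$ is the integrated density of states. At almost every zero of $\gamma(y_*,\cdot)$, Kotani theory gives the $L^2$ conjugacy [Si], and $N'>0$ by [DS]. Thus excluding a null set of rotation numbers removes only a null set of these energies.

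The analytic conjugacy gives an analytic invariant section with values in $\mathbb C_+$. Propagating it through one period gives $g$, the ratio $u_{n-1}/u_n$. The rotation number is $\pm q\theta_*$ mod 1, so (3) also holds after removing null sets. ∎

Fix a regular pair and write $T_*=T_{y_*}$. By (3), the equation $T_*^{-1}\psi-\psi=\log g-\langle\log g\rangle$ has an analytic solution. Put $\Phi_*=e^\psi(1,g)^{\mathsf T}$ and $B_*=(\Phi_*,\overline{\Phi_*})$. Then
$$S_{E_*}B_*=(T_*B_*)\Lambda(\theta_*).$$
The determinant $\det B_*=-2i|e^\psi|^2\operatorname{Im}g$ is $T_*$-invariant, hence constant.

Fix $h>0$ such that $F$ and $B_*$ extend holomorphically to $|\operatorname{Im}x|<3h$. Put
$$\nu=\frac1{4\pi}\Big\langle\frac1{\operatorname{Im}g}\Big\rangle>0.$$

### Choice of gap labels

Choose integer pairs $(k,l)$ with $k\to+\infty$ as follows.

- If $f$ is a trigonometric polynomial, let $k$ be a multiple of its degree. Otherwise require $\hat f(k)\ne0$.
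- Require
$$c(k,l):=\frac1q\sum_{n\bmod q}e(kP(n)-ln/q)\ne0.$$
By Parseval, this holds for all $l$ in some residue class mod $q$.
- Within that class, choose $l$ so that $|2\theta_*-l/q-ky_*|\le1$.

From now on, $y$ and $\theta$ are tied by the resonance relation
$$2\theta=ky+l/q.\tag{4}$$
Thus $\chi:=\chi_{k,l}$ satisfies $T_y\chi=e(2\theta)\chi$.

For small $\delta>0$ and $|s|\le3$, put $\theta(s)=\theta_*+\delta s$ and define $y(s)$ by (4). Then $|y(s)-y_*|\le2/k$.

**Proposition 4.** *Let $\delta$ be small and $k\ge\delta^{-2}$. There are a compact set $\mathcal K\subset[-1,1]$ and a real function $E(s)=E_*+\delta w(s)$ on $\mathcal K$ with the following properties. We have $|\mathcal K|\to2$ as $\delta\to0$, and $w(s)-s/\nu$ has supremum and Lipschitz norms $O(\delta)$. Moreover, one of these alternatives holds.*

*(a) For almost every $s\in\mathcal K$, the exponent $\gamma$ is positive on a neighbourhood of $(y(s),E(s))$ in $\mathbb R^2$.*

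*(b) On the disc $|s-i/2|<1/4$ there are a holomorphic function $E(s)=E_*+O(\delta)$ and matrix functions $B_s=B_*+O(\delta)$, holomorphic on $|\operatorname{Im}x|<h/2$, such that*
$$S_{E(s)}B_s=(T_{y(s)}B_s)\Lambda(\theta(s)).\tag{5}$$

*All estimates are uniform in $k$.*

**Proposition 5.** *For each sufficiently small fixed $\delta$, alternative (b) fails for all large $k$ in the chosen sequence.*

### Proof of Theorem D

Suppose that $Z=\{E:\int_Y\gamma(y,E)\,dy=0\}$ has positive measure. By Fubini and Lemma 3, there is a regular pair in which $y_*$ is a density point of $Y$ and $E_*$ is a density point of $Z$.

On $\mathcal K$ we have
$$|E(s)-E_*|\le2\delta/\nu,\qquad|E(s)-E(s')|\ge\delta|s-s'|/(2\nu).$$
We can therefore fix $\delta$ so small that $|\{s\in\mathcal K:E(s)\in Z\}|>1$ for every $k\ge\delta^{-2}$.

The set of $s\in[-1,1]$ for which $y(s)$ is not a density point of $Y$ has measure at most
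$$\frac k{2\delta}\,\big|[y_*-2/k,\,y_*+2/k]\setminus Y\big|,$$
which tends to zero as $k\to\infty$.

For large $k$, alternative (a) holds. Hence there is an $s$ such that $E(s)\in Z$, the point $y(s)$ is a density point of $Y$, and $\gamma(\cdot,E(s))>0$ near $y(s)$. This contradicts the definition of $Z$. ∎

## 5. Proof of Proposition 4

Constants in this section do not depend on $\delta$ or $k$.

### Step 1. The parameter domain

Let $\mathcal K$ be the set of $s\in[-1,1]$ such that
$$\|jy\|_q\ge\tfrac\kappa2|j|^{-10}\quad(j\ne0),\qquad\|2\theta-jy\|_q\ge\tfrac\kappa2(1+|j|)^{-10}\quad(j\ne k).\tag{6}$$
For small $\delta$, (3) implies the first inequality when $|j|\le k^{1/4}$, and the second when $|j|\le\delta^{-1/4}$.

For the remaining $j$, the affine functions of $s$ in (6) have slopes of modulus
$$2\delta|j|/k\ge|j|^{-5}\qquad\text{and}\qquad2\delta|k-j|/k\ge\delta/|j|\ge|j|^{-5},$$
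respectively. An affine function $t(s)$ of slope $a$ satisfies $\|t(s)\|_q<\eta$ on a subset of $[-1,1]$ of measure at most $C\eta(1+1/|a|)$. Hence
$$2-|\mathcal K|\le C\sum_{|j|>\delta^{-1/4}}|j|^{-5}=O(\delta).$$

Define
$$\mathcal S=\{s\in\mathbb C:\operatorname{dist}(\operatorname{Re}s,\mathcal K)\le\operatorname{Im}s\le1\}.$$
This is the closure of a Jordan domain with rectifiable boundary. Its boundary contains $\mathcal K$, and its interior contains the disc in (b).

The inequalities (6) hold on $\mathcal S$ with $\kappa/2$ replaced by $\kappa/6$. Indeed, given $s\in\mathcal S$, choose $s'\in\mathcal K$ with $|\operatorname{Re}s-s'|\le\operatorname{Im}s$. For every real affine function $t$,
$$|t(s)-t(s')|\le\sqrt2\,|\operatorname{Im}t(s)|\le\sqrt2\,\|t(s)\|_q .$$
Therefore $\|t(s')\|_q\le3\|t(s)\|_q$.

### Step 2. The linear equation

Let $\mathfrak B$ be the Banach algebra of Lipschitz functions of $(s,w)\in\mathcal S\times\{|w|\le4/\nu\}$ that are holomorphic in the interior. For $X=\sum X_{j,r}\chi_{j,r}$ with $X_{j,r}\in M_2(\mathfrak B)$, use the row-sum matrix norm and put
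$$\|X\|_{h'}=\sum_{j,r}\|X_{j,r}\|e^{2\pi h'|j|}.$$

Define
$$\mathcal TX=\Lambda(\theta)^{-1}(T_yX)\Lambda(\theta).$$
This map is multiplicative. Identities involving it are read for real $x$, which is legitimate because $|\operatorname{Im}y|<h/4$. It fixes every element of the algebra
$$\mathcal N=\left\{\begin{pmatrix}a&b\chi\\b'\chi^{-1}&a'\end{pmatrix}:a,a',b,b'\in\mathfrak B\right\}.$$
Let $\Pi$ be the projection onto $\mathcal N$ that discards all other Fourier coefficients. It has norm one.

On the other coefficients, $\mathcal T-1$ multiplies by $e(t)-1$, where $t=jy+r/q$ or $t=jy+r/q\mp2\theta$. Step 1 bounds the $\mathfrak B$-norm of the reciprocal by $C(1+|j|)^{21}$. Thus, if $\Pi R=0$, the equation $\mathcal TX-X=R$ has a solution with $\Pi X=0$ and
$$\|X\|_{h'-\sigma}\le C\sigma^{-21}\|R\|_{h'}.\tag{7}$$
If $R$ is traceless, so is $X$.

### Step 3. Newton iteration

Put
$$A=\Lambda(\theta)^{-1}(T_yB_*)^{-1}S_{E_*+\delta w}B_* .$$
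Then $\det A=1$. Since $1/k\le\delta^2$, we have, in the norm $\|\cdot\|_h$,
$$A=I+\delta\big(wK-2\pi is\operatorname{diag}(1,-1)\big)+O(\delta^2),\qquad K=B_*^{-1}\begin{pmatrix}0&0\\-1&0\end{pmatrix}B_*.\tag{8}$$
Direct computation gives $K_{11}=-K_{22}=i/(2\operatorname{Im}g)$. Hence $\langle K_{11}\rangle=2\pi i\nu$.

We construct $B$ and $U\in\mathcal N$, both of determinant one, such that
$$AUB=\mathcal TB,\qquad\|B-I\|_{h/2}=O(\delta),\qquad\|U-I+\Pi(A-I)\|_{h/2}=O(\delta^2).\tag{9}$$

Start with $B_0=U_0=I$ and put $h_m=\frac h2(1+2^{-m})$. Suppose that
$$(\mathcal TB_m)^{-1}AU_mB_m=e^{R_m},$$
where $R_m$ is traceless, $\varepsilon_m=\|R_m\|_{h_m}$ is small, and $B_m$ is close to $I$.

The map $M\mapsto\Pi(B_m^{-1}MB_m)$ is close to the identity on the traceless part of $\mathcal N$. So there is a unique traceless $M_m\in\mathcal N$ with
$$\Pi(R_m+B_m^{-1}M_mB_m)=0,$$
and $\|M_m\|_{h_m}\le2\varepsilon_m$. Use (7) to solve
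$$\mathcal TX_m-X_m=R_m+B_m^{-1}M_mB_m .$$
Then $\|X_m\|_{h_{m+1}}\le C2^{21m}\varepsilon_m$. By the equation, $\mathcal TX_m$ satisfies a bound of the same form.

Set $B_{m+1}=B_me^{X_m}$ and $U_{m+1}=U_me^{M_m}$. The new error is
$$e^{R_{m+1}}=e^{-\mathcal TX_m}\,e^{R_m}\,e^{B_m^{-1}M_mB_m}\,e^{X_m}.$$
Its first-order terms cancel, so $\varepsilon_{m+1}\le C2^{42m}\varepsilon_m^2$.

Since $\varepsilon_0=O(\delta)$, the iteration converges for small $\delta$, with $\sum_m2^{21m}\varepsilon_m=O(\delta)$ and $\sum_{m\ge1}\varepsilon_m=O(\delta^2)$. As $M_0=-\Pi\log A$, this proves (9).

For real $(s,w)$, the matrix $A$ is invariant under complex conjugation followed by interchange of the two rows and of the two columns. Every step preserves this symmetry. Writing the coefficients of $U$ as in the definition of $\mathcal N$, we obtain $a'=\bar a$ and $b'=\bar b$ for real $(s,w)$.

### Step 4. Choosing the energy

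By (8) and (9),
$$\frac{a-a'}{-4\pi i\delta}=\nu w-s+O(\delta)\quad\text{in }\mathfrak B .$$
The contraction principle gives a solution $w(s)$ of $a=a'$. The function $w(s)-s/\nu$ has supremum and Lipschitz norms $O(\delta)$. It is holomorphic inside $\mathcal S$ and real on $\mathcal K$.

Substitute $w=w(s)$. Now $b,b'=O(\delta)$ are continuous on $\mathcal S$ and holomorphic inside it, and $a=a'=\sqrt{1+bb'}$.

Suppose that $b$ vanishes on a subset of $\mathcal K$ of positive measure. Then so does $b'$. By the Riesz–Privalov uniqueness theorem for domains with rectifiable boundary, $b\equiv b'\equiv0$. Thus $U=I$, and (b) holds with $B_s=B_*B$.

Otherwise, $b(s)\ne0$ for almost every $s\in\mathcal K$. Fix such an $s$. By (9), conjugation by $B_*B$ transforms $S_{E(s)}$ into
$$\widetilde S=\Lambda(\theta)B^{-1}U^{-1}B=\Lambda(\theta)\left[I-\begin{pmatrix}0&b\chi\\\overline{b\chi}&0\end{pmatrix}+O(\delta|b|)\right].$$
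For $p\in\Omega$ and $v\in\mathbb C^2$, define
$$Q_p(v)=-\frac2{|b|}\operatorname{Re}\big(\overline{b\chi(p)}\,v_1\bar v_2\big).$$
Let $p'=p+(1,y)$. Since $\chi(p')=e(2\theta)\chi(p)$,
$$Q_{p'}(\widetilde S(p)v)=Q_p(v)+(2+O(\delta))\,|b|\,|v|^2 .$$
By compactness, the inequality $Q_{p'}(\widetilde Sv)\ge Q_p(v)+|b||v|^2$ persists for all nearby real $(y,E)$, with the same conjugacy and the same forms.

Since $Q_p(v)\le|v|^2$, every vector with $Q_p(v)>0$ grows at a uniform exponential rate. This proves (a). ∎

## 6. Proof of Proposition 5

Fix a small $\delta$, and suppose that (b) holds for infinitely many $k$. Constants may now depend on $\delta$, but not on $k$.

We interpret (5) as a double eigenvalue of an operator and continue it to $\operatorname{Im}y=+\infty$. The main task is to identify which unperturbed eigenvalue it approaches.

### Step 1. Floquet solutions at the frequency $y_*$

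Let $N$ be the integrated density of states at $y_*$. For $E\in\mathbb C_+$, put
$$\Theta(E)=\frac i{2\pi}\int\log(E-t)\,dN(t).$$
Then $\operatorname{Re}\Theta'>0$, so $\Theta$ is injective on $\mathbb C_+$. Also,
$$e(-\Theta(E))=E+O(1)\qquad(E\to\infty).\tag{10}$$
Along solutions of $\dot E=i/\Theta'(E)$, the imaginary part of $E$ increases, and (10) prevents blow-up in finite time. Hence $\Theta(\mathbb C_+)$ is invariant under upward translation, and $\operatorname{Im}\Theta^{-1}$ increases along upward vertical rays.

**Lemma 6.** *For $\eta>0$ and $\operatorname{Im}E\ge\eta$, there are matrix functions $W_E$, continuous in $E$, such that*
$$S_EW_E=(T_*W_E)\Lambda(\Theta(E)).$$
*The functions $W_E^{\pm1}$ are holomorphic and bounded on a strip in $x$. The strip and the bound depend only on $\eta$.*

*Proof.* Work on a strip where $|\operatorname{Im}F|\le\eta/2$. The continued fractions
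$$g_\pm=E-F-\frac1{T_*^{\pm1}g_\pm}$$
converge there by the Schwarz lemma. They satisfy $\operatorname{Im}g_\pm\ge\eta/2$ and $g_\pm=E+O(1)$.

For real $x$, the functions $-1/g_\pm$ are the Weyl functions. The Thouless formula therefore gives $\frac i{2\pi}\langle\log g_\pm\rangle=\Theta(E)$.

The matrix
$$W=\begin{pmatrix}1/g_+&1\\1&1/T_*^{-1}g_-\end{pmatrix}$$
satisfies $S_EW=(T_*W)\operatorname{diag}(1/g_+,g_-)$ and is uniformly bounded. Its determinant is $-(g_+-1/T_*^{-1}g_-)/g_+$. This is bounded away from zero: the expression in parentheses has imaginary part at least $\eta/2$, and the determinant tends to $-1$ as $E\to\infty$.

The functions $\log g_\pm-\langle\log g_\pm\rangle$ are uniformly bounded. By (3), the equations
$$\psi_\pm-T_*\psi_\pm=\pm\big(\log g_\pm-\langle\log g_\pm\rangle\big)$$
have uniformly bounded mean-zero solutions on a smaller strip. Take $W_E=W\operatorname{diag}(e^{\psi_+},e^{\psi_-})$. ∎

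Suppose now that $S_E\Phi=e(\theta)T_y\Phi$, with $\operatorname{Im}E\ge\eta$ and $|y-y_*|$ small. Then $v=W_E^{-1}\Phi$ satisfies
$$e(\theta)T_yv=\big(I+O(|y-y_*|)\big)\Lambda(\Theta(E))\,v,\tag{11}$$
uniformly in $E$. The factor in parentheses is $(T_yW_E)^{-1}T_*W_E$.

### Step 2. Continuing the double eigenvalue

For $\theta\in\mathbb C_+$, define $y$ by (4). Put $\tau=\operatorname{Im}y=2\operatorname{Im}\theta/k$. On $L^2(\Omega)$, consider
$$\mathcal L(\theta)=D(\theta)+F,\qquad D(\theta)=e(\theta)T_y+e(-\theta)T_y^{-1}.$$
The operator $D$ is diagonal in the basis $\chi_{j,r}$, with eigenvalues
$$\zeta_{j,r}=2\cos2\pi(\theta+jy+r/q),\qquad\Big||\zeta_{j,r}|-e^{2\pi\tau|j+k/2|}\Big|\le1.\tag{12}$$
Thus $\mathcal L$ has compact resolvent, locally holomorphic in $\theta$. Each of its eigenvalues lies within $\|F\|_\infty$ of some $\zeta_{j,r}$. By (4),
$$\zeta:=2\cos2\pi\theta=\zeta_{0,0}=\zeta_{-k,-l}.$$

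The equation $\mathcal L\varphi=E\varphi$ is equivalent to
$$S_E\Phi=e(\theta)T_y\Phi,\qquad\Phi=(\varphi,\ e(-\theta)T_y^{-1}\varphi)^{\mathsf T}.$$
By (5), the first column of $B_s$ and $\chi^{-1}$ times its second column are independent solutions. So $E(s)$ is an eigenvalue of $\mathcal L(\theta(s))$ of geometric multiplicity at least two.

For fixed $k$, choose a large integer $M$. By (12), the circle $|E|=e^{2\pi\tau(M+1/4)}$ lies in the resolvent set throughout the half-plane $\operatorname{Im}\theta>\delta/4$. It also encloses $E(s)$.

The part of $\mathcal L(\theta)$ inside this circle is similar to a holomorphic family of finite matrices [Ka, Ch. VII, §1.3]. The eigenvalue germ $E(s)$ therefore continues along every path in the half-plane that avoids a certain discrete set. Its geometric multiplicity remains at least two, because the relevant minors vanish identically.

Put $\theta_0=\theta_*+i\delta/2$. Choose $\theta_1$ with $|\theta_1-\theta_0|<1/k$ such that the ray
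$$\mathcal R=\theta_1+i[0,\infty)$$
avoids that discrete set. We obtain a continuous eigenvalue $E(\theta)$ on $\mathcal R$, everywhere of geometric multiplicity at least two.

### Step 3. The start of the ray

We claim that $\theta_0\in\Theta(\mathbb C_+)$ and that, along a subsequence of $k$,
$$E(\theta_1)\to\Theta^{-1}(\theta_0),\qquad\Theta(E(\theta_1))-\theta_1=O(1/k).\tag{13}$$

Let $\Phi_k$ be the first column of $B_s$ at $\theta(s)=\theta_1$. By Montel's theorem, we may assume that $E(\theta_1)\to E_0$ and that $\Phi_k\to\Phi_\infty$ on a fixed strip. Then
$$S_{E_0}\Phi_\infty=e(\theta_0)T_*\Phi_\infty,\qquad\Phi_\infty=e^{\psi+\xi}(1,g_\infty)^{\mathsf T},$$
where $\xi=O(\delta)$ and $g_\infty=g+O(\delta)$, with the uniform constants of Proposition 4.

For small $\delta$, it follows that $\operatorname{Im}g_\infty>0$. The second row of the equation gives
$$\log g_\infty-\log g=-2\pi i(\theta_0-\theta_*)+T_*^{-1}\xi-\xi .$$
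No multiple of $2\pi i$ appears, since both sides are small. Hence $\frac i{2\pi}\langle\log g_\infty\rangle=\theta_0$.

The solution $u_n=e(n\theta_0)T_*^ne^{\psi+\xi}$ decays at $+\infty$. Green's identity gives
$$\operatorname{Im}E_0\sum_{n\ge0}|u_n|^2=|u_0|^2\operatorname{Im}g_\infty>0 .$$
Thus $E_0\in\mathbb C_+$. Uniqueness of the decaying solution gives $g_\infty=g_+$, and therefore $\Theta(E_0)=\theta_0$.

The vector $\Phi_\infty$ is consequently a scalar multiple of the first column of $W_{E_0}$. The scalar is $T_*$-invariant, so it is a nonzero constant $c_0$. Hence $W_{E(\theta_1)}^{-1}\Phi_k\to(c_0,0)^{\mathsf T}$ uniformly.

Taking the mean of the first component of (11) now gives
$$e(\theta_1)-e\big(\Theta(E(\theta_1))\big)=O(1/k).$$
Both arguments tend to $\theta_0$, so (13) follows.

### Step 4. Following the eigenvalue to a fixed height

Choose a closed disc $\Delta\subset\Theta(\mathbb C_+)$ with centre $\theta_0$ and radius $r_0$. By Step 1, there is $\eta>0$ such that
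$$\operatorname{Im}\Theta^{-1}\ge2\eta\quad\text{on }\Delta+i[0,\infty).$$

On $\mathcal R$ we have $|\operatorname{Re}y-y_*|\le2/k$ and $\tau\ge\delta/(2k)$. Hence $|y-y_*|\le C_1\tau$.

Let $\Gamma=y\mathbb Z+q^{-1}\mathbb Z$. This is a lattice in $\mathbb C$ containing $2\theta$. We need two facts about it.

**(i)** *As $\tau\to0$, we have $\tau^{-1}\min\{|t|:t\in\Gamma\setminus\{0\}\}\to\infty$, uniformly in $k$.*

Write $t=jy+r/q$ and fix $M$. If $|j|\ge M$, then $|t|\ge M\tau$. If $0<|j|<M$, then $|t|\ge\kappa M^{-2}-MC_1\tau$ by (3). If $j=0$, then $|t|\ge1/q$. This proves (i).

**(ii)** *If $\tau$ is small and $E$ is an eigenvalue of $\mathcal L(\theta)$ with $\operatorname{Im}E\ge\eta$, then $\operatorname{dist}(\Theta(E)-\theta,\Gamma)\le C_2\tau$.*

The domain of $T_y$ is the Hardy space of the strip $0<\operatorname{Im}x<\tau$. It contains $\Phi$ and is preserved by $W_E^{-1}$, so (11) holds in $L^2$. With $v'=\Lambda(\Theta(E))v$, it gives
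$$\big\|\big(e(\theta)\Lambda(\Theta(E))^{-1}T_y-1\big)v'\big\|_2\le C\tau\|v'\|_2 .$$
The operator $e(\theta)\Lambda(\Theta(E))^{-1}T_y$ is diagonal, with eigenvalues $e(\theta\mp\Theta(E)+t)$ for $t\in\Gamma$. One of these must lie within $C\tau$ of $1$. Since $2\theta\in\Gamma$, either sign proves (ii).

Now fix $\tau_0>0$, independent of $k$, with $C_2\tau_0<r_0/2$. Take it so small that, for $\tau\le\tau_0$, statement (ii) applies and every nonzero element of $\Gamma$ has modulus greater than $3C_2\tau$.

We claim that, for large $k$,
$$E(\theta)\in\mathbb C_+,\qquad|\Theta(E(\theta))-\theta|\le C_2\tau\qquad(\theta\in\mathcal R,\ \tau\le\tau_0).\tag{14}$$

At $\theta_1$ we have $\tau\asymp1/k$. By (13) and (i), the lattice point supplied by (ii) must be zero. So (14) holds at $\theta_1$.

Wherever (14) holds, $\Theta(E(\theta))$ lies in $\Delta+i[0,\infty)$, so $\operatorname{Im}E(\theta)\ge2\eta$. The set where (14) holds is therefore closed, and (ii) applies near each of its points. By continuity and the separation of $\Gamma$, the lattice point in (ii) remains zero nearby. The set is thus also open, which proves (14).

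### Step 5. Identifying the eigenvalue

At $\tau=\tau_0$ we have $\operatorname{Im}\theta=k\tau_0/2$. By (14), the corresponding eigenvalue $E=E(\theta)$ tends to infinity with $k$.

Choose $\zeta_{j,r}$ within $\|F\|_\infty$ of $E$. Write it as $2\cos2\pi\theta'$, with $\theta'\in\theta+\Gamma$ and $\operatorname{Im}\theta'\ge0$. This is possible because $\theta+\Gamma$ is symmetric about zero. By (10),
$$e(-\theta')=E+O(1)=e(-\Theta(E))+O(1).$$
After changing $\theta'$ by an integer, we get $\theta'=\Theta(E)+o(1)$. Hence
$$|\theta'-\theta|\le C_2\tau_0+o(1).$$
For large $k$, this forces $\theta'=\theta$. Thus $|E-\zeta|\le\|F\|_\infty$ at $\tau=\tau_0$.

For $\tau\ge\tau_0$ and $t\in\Gamma\setminus\mathbb Z$, the quantity $|e(-t)-1|$ has a positive lower bound depending only on $\tau_0$ and $q$. Writing each $\zeta_{j,r}$ as above, we obtain, for large $k$,
$$|\zeta_{j,r}-\zeta|\ge c_1|\zeta|\qquad\text{unless }\chi_{j,r}\in\{1,\chi^{-1}\}.\tag{15}$$

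Fix one such $k$, so large that $c_1|\zeta|>3\|F\|_\infty$ for all $\tau\ge\tau_0$. By continuity,
$$|E(\theta)-\zeta|\le\|F\|_\infty\qquad(\theta\in\mathcal R,\ \tau\ge\tau_0).\tag{16}$$

### Step 6. The contradiction at infinity

Keep $k$ fixed and let $\tau\to\infty$ along $\mathcal R$. Let $\Pi_0$ be the orthogonal projection onto $\operatorname{span}\{1,\chi^{-1}\}$. Let $G$ equal $(E-D)^{-1}$ on the orthogonal complement and zero on this span. By (15) and (16), $\|G\|=O(1/|\zeta|)$.

Every eigenfunction satisfies $\varphi=\Pi_0\varphi+GF\varphi$. Thus $\Pi_0$ is injective on the eigenspace. That space has dimension at least two, so some eigenfunction has $\Pi_0\varphi=\chi^{-1}$.

This eigenfunction has mean zero. Taking the mean of $(E-D)\varphi=F\varphi$ gives
$$0=\langle F\varphi\rangle=\sum_{m\ge1}\big\langle F(GF)^{m-1}\chi^{-1}\big\rangle.\tag{17}$$

If $f$ is not a trigonometric polynomial, the right side tends to
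$$\langle F\chi^{-1}\rangle=\hat f(k)\,c(k,l)\ne0,$$
a contradiction.

Suppose instead that $f$ has degree $p$, and write $k=m_0p$. Multiplication by $F$ raises the $x$-frequency by at most $p$, and $G$ preserves it. So the terms of (17) with $m<m_0$ vanish.

In the term $m=m_0$, every factor $F$ must raise the frequency by exactly $p$. The intermediate frequencies satisfy $-k<j<0$. For these, (12) gives $\zeta_{j,r}=o(|\zeta|)$, so $G$ acts as $\zeta^{-1}(1+o(1))$.

The terms with $m>m_0$ sum to $O(|\zeta|^{-m_0})$. Hence (17) becomes
$$0=\zeta^{1-m_0}\big(\hat f(p)^{m_0}c(k,l)+o(1)\big),$$
again a contradiction.

This proves Proposition 5, and with it Theorems A–D. ∎
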